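\documentclass[10pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Av}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\renewcommand{\div}{\operatorname{div}}

\title{An Onsager-type theorem for the propagation of smoothness in SQG and Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded weak solution of the surface quasi-geostrophic (SQG) equations propagates local smoothness. If the solution is smooth in a ball at one instant, then it stays smooth in a smaller ball moving with the fluid, for a time which respects the scaling, however rough it is elsewhere. No energy inequality is assumed. The same holds, in every dimension, for Euler flows of class $C^\alpha$ with $\alpha>1/3$, and for bounded Euler flows obeying the local energy inequality. Both statements fail below the respective Onsager exponents. It follows that a turbulent region grows no faster than Richardson's law allows. The proof is an induction on the frequency in a nested family of shrinking cones.
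\end{abstract}
\maketitle

\section{Introduction}

Let $\La=(-\Delta)^{1/2}$ and $\nu\ge0$. We study the SQG equations on $\T^2$,
\begin{equation}\label{sqg}
\pa_t\theta+\div(u\theta)=\nu\Delta\theta,\qquad u=\na^\perp\La^{-1}\theta,
\end{equation}
and the incompressible Euler and Navier--Stokes equations on $\T^d$, $d\ge2$,
\begin{equation}\label{euler}
\pa_tu+\div(u\otimes u)+\na p=\nu\Delta u,\qquad \div u=0.
\end{equation}
The main case is $\nu=0$, and our estimates are uniform in $\nu$.

Smooth inviscid solutions of \eqref{sqg} conserve the Hamiltonian $\frac12\int|\La^{-1/2}\theta|^2$ and the Casimirs $\int G(\theta)$. Isett and Vicol \cite{IV} showed that the Hamiltonian is conserved as soon as $\theta\in L^3_{t,x}$. Following Buckmaster, Shkoller and Vicol \cite{BSV}, it was proved by Dai, Giri and Radu \cite{DGR}, and independently by Isett and Looi \cite{IL}, that this is sharp on the H\"older scale: there are non-zero solutions in $C^0_tC^{0-}_x$ with compact support in time. See \cite{BJN} for flexibility on the Lebesgue scale. For Euler, the corresponding threshold is $1/3$ \cite{CET,Is,GR}.

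The authors of \cite{DGR} single out, as a more basic problem, the behaviour of solutions \emph{above} the Hamiltonian threshold. There, $\|\theta\|_{L^2}$ is known to be conserved only beyond $C^{1/3}$. They observe that such solutions cannot be compactly supported in time, and that this stands in the way of the usual constructions. That obstruction is global. It does not prevent a solution which is rough in one part of the torus from becoming rough everywhere at once. Since the equations are non-local, and since the Hamiltonian is a weak norm, it is not clear that anything prevents this.

We show that the obstruction is local. A bounded weak solution cannot create roughness, or a Casimir anomaly, in a region where it is smooth, until a definite time has passed. Thus the Onsager exponents, which were introduced as thresholds for a conservation law, are also the thresholds for the propagation of smoothness.

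The results below are on the rigid side only. We do not decide whether $1/3$ is the sharp exponent for the conservation of $\|\theta\|_{L^2}$, and in this respect we fall short of the problem raised in \cite{DGR}.

The proof draws on several known ideas. The relative energy method gives global weak--strong uniqueness for Euler \cite{BDS} and for SQG \cite{Mar}; see also \cite[Section 4]{Yuz}. For hyperbolic systems it can be localized in a cone \cite{Daf,Wie}. In our setting there is no smooth solution to compare with, because the flow in a ball is not determined by the data in that ball. We compare the solution instead with its own low frequencies, as in the flux estimates of \cite{CET,CCFS}, and we use a different cone at each frequency, in the manner of De Giorgi. The cancellation in high-high interactions is the commutator structure of \cite{Res}; see also \cite{IM}. For Navier--Stokes, local-in-space regularity near the initial time is due to Jia and \v Sver\'ak \cite{JS}, whose argument is parabolic. Local continuation criteria for Euler flows which are already regular before a given time are found in \cite{CW}. We know of no earlier result of the present type for weak solutions of either inviscid equation.

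\subsection{Notion of weak solutions and the main results}

\begin{defn}
A \emph{bounded weak solution} of \eqref{sqg} or \eqref{euler} on $[0,T_0]$ is a distributional solution which belongs to $L^\infty_{t,x}$ and is weakly continuous in time with values in $L^2$. In \eqref{euler} we take $p=(-\Delta)^{-1}\div\div(u\otimes u)$. A bounded weak solution of \eqref{euler} is \emph{locally dissipative} if $\nu>0$, or if $\nu=0$ and
\begin{equation}\label{lei}
\frac12\int|u|^2\phi\,dx\Big|_0^t\le\int_0^t\!\!\int\frac12|u|^2\pa_t\phi+\Big(\frac12|u|^2+p\Big)u\cdot\na\phi\,dx\,d\tau
\end{equation}
for all $t\in[0,T_0]$ and all Lipschitz $\phi\ge0$.
\end{defn}

For $\nu>0$, bounded solutions of \eqref{euler} are smooth at positive times and lie in $C_tL^2\cap L^2_tH^1$. For $\nu=0$, \eqref{lei} holds with equality if $u\in L^\infty_tC^\alpha_x$ with $\alpha>1/3$ \cite{CET,DR}. Resnick \cite{Res} constructed global weak solutions of \eqref{sqg}, and these are bounded when the datum is.

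We identify functions on the torus with periodic functions on $\R^d$. For $0\le\alpha<1$ let $[f]_\alpha$ be the essential supremum of $|f(x)-f(y)|/|x-y|^\alpha$, so that $[f]_0$ is the oscillation of $f$. Local smoothness is measured by
\[
\|f\|_{s,x,r}=\inf_{a\ \mathrm{constant}}\|f(x+r\,\cdot)-a\|_{H^s(B_1)}.
\]

\begin{thm}[Main Theorem]\label{thm.sqg}
Let $0\le\alpha<1$ and $s>2$. There are $c,C>0$, depending only on $\alpha$ and $s$, with the following property. Let $\theta$ be a bounded weak solution of \eqref{sqg} on $[0,T_0]$, let $x_0\in\R^2$ and $r>0$, and suppose that
\[
A:=r^\alpha\sup_t[\theta(t)]_\alpha+\|\theta(0)\|_{s,x_0,3r}<\infty .
\]
Put $T=\min\{T_0,cr/A\}$. Then there is a $C^1$ curve $X$ with $X(0)=x_0$ such that, for $0\le t\le T$,
\[
\|\theta(t)\|_{s,X(t),r}+\|u(t)\|_{s,X(t),r}\le CA,\qquad X'(t)=u(X(t),t).
\]
If also $\theta(0)\in H^\sigma(B_{3r}(x_0))$ for some $\sigma>s$, then $\|\theta(t)\|_{\sigma,X(t),r}$ and $\|u(t)\|_{\sigma,X(t),r}$ are bounded on the same interval $[0,T]$. In particular, $C^\infty$ regularity in space is propagated.
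\end{thm}

With $\alpha=0$ the theorem applies to every bounded weak solution. When $\nu=0$, the symmetry $\theta(x,t)\mapsto-\theta(x,-t)$ gives the same conclusion backward in time.

\begin{thm}\label{thm.euler}
Let $d\ge2$, $0\le\alpha<1$ and $s>1+d/2$. Theorem \ref{thm.sqg} holds, with $u$ in place of $\theta$ and with constants depending also on $d$, for locally dissipative bounded weak solutions of \eqref{euler}. In particular, it holds for every weak solution of the Euler equations in $L^\infty_tC^\alpha_x$ with $\alpha>1/3$.
\end{thm}

\begin{rem}[Sharpness]
Consider a non-zero solution of SQG from \cite{DGR,IL}, or of Euler in $C^\alpha$, $\alpha<1/3$, from \cite{Is,GR}, which vanishes up to a time $t_0$ and not on any longer interval. If smoothness were propagated from $t_0$ near every point, a finite covering would make the solution classical for a short time after $t_0$, and hence zero. So the exponents $0$ for SQG and $1/3$ for Euler cannot be lowered. The same argument, applied to the solutions of \cite{IV}, shows that theorem \ref{thm.sqg} fails for active scalars with non-odd multipliers, even for H\"older continuous solutions. Finally, $H^s$ regularity with $1<s<2$ can be lost instantly by solutions of SQG \cite{CMX}.
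\end{rem}

The next statement bounds the growth of a turbulent region. In it, $f$ stands for $\theta$ in the case of \eqref{sqg} and for $u$ in the case of \eqref{euler}.

\begin{cor}\label{cor.zone}
Let $\nu=0$, and let $f$ be a solution as in theorem \ref{thm.sqg} or \ref{thm.euler}, with $\sup_t[f(t)]_\alpha\le B$. Let $\Sigma\subset\T^d$ be closed and non-empty, and let $s>1+d/2$ be an integer. Suppose that $f(0)$ is smooth off $\Sigma$, with
\[
|\na^mf(x,0)|\le B\operatorname{dist}(x,\Sigma)^{\alpha-m},\qquad 1\le m\le s.
\]
There is $C=C(d,\alpha,s)$ such that, for every $t\le T_0$, the function $f(t)$ is smooth outside a closed set of measure at most
\[
m(t):=\big|\{x\in\T^d:\operatorname{dist}(x,\Sigma)\le C(Bt)^{1/(1-\alpha)}\}\big|.
\]
For SQG, moreover, every bounded continuous $G$ satisfies
\[
\Big|\int G(\theta(t))\,dx-\int G(\theta(0))\,dx\Big|\le 2\|G\|_{L^\infty}\,m(t).
\]
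\end{cor}

For $\alpha=1/3$, the width $t^{3/2}$ is that of Richardson's law. For a sharp front of SQG or a vortex sheet of Euler, we take $\alpha=0$ and obtain $m(t)=O(t)$. Linear growth is the rate seen in the solutions built from a flat vortex sheet in \cite{Sz,GK}.

Theorem \ref{thm.sqg} also has a consequence for the inviscid limit. By the maximum principle, it applies to the viscous solutions with a fixed bounded datum, with the same $A$ for all $\nu$. The dissipation $\nu\iint|\na\theta|^2$ in the tube $\bigcup_{t\le T}B_r(X(t))\times\{t\}$ is therefore $O(\nu)$.

\subsection{Further questions}
The sharpness of $1/3$ for the $L^2$ norm of SQG remains the main question. By theorem \ref{thm.sqg}, a bounded solution which is smooth on an open set at some instant has no anomaly near that set for a short time. An iteration aiming at this exponent therefore cannot switch on its oscillations from a smooth state, even locally.

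It would also be interesting to know whether boundedness can be replaced by $\theta\in L^\infty_tL^p_x$ with $3\le p<\infty$. We expect not, since small vortex pairs can then travel arbitrarily fast.

\subsection{Outline of the paper}
Section \ref{sec.ha} contains weighted Fourier multiplier estimates. In section \ref{sec.ind} we state the main inductive proposition and deduce the results above from it. The proposition is proved for SQG in section \ref{sec.sqg} and for Euler in section \ref{sec.euler}.

\section{Preliminary harmonic analysis}\label{sec.ha}

All integrals are over $\R^d$ unless stated otherwise. Implicit constants may depend on $d$ and $\alpha$, but never on the period or on $\nu$. We will use a large parameter $N\ge14+d$. Dependence on $N$ is always displayed, as in $\lesssim_N$, and $j_0=j_0(N)\ge20$ denotes a sufficiently large integer. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, and call the support of the Fourier transform of a function its spectrum.

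Fix a real radial $\varphi\in C_c^\infty(\{1/2<|\xi|<2\})$ with $\sum_{k\in\Z}\varphi(2^{-k}\xi)^2=1$ for $\xi\ne0$. Put
\[
P_k=\varphi(2^{-k}D),\qquad f_k=P_k^2f,\qquad f_{\ge j}=\sum_{k\ge j}f_k,\qquad f_{<j}=f-f_{\ge j}.
\]
The symbol of $f\mapsto f_{<j}$ equals $1$ for $|\xi|\le2^{j-1}$ and vanishes for $|\xi|\ge2^j$.

Given $j\ge0$, an \emph{average at scale $2^{-j}$} is an operator
\[
\Av g(x)=\int|g(x-h)|\,d\mu(h),\qquad \mu\ge0,\qquad \int\langle2^jh\rangle^m\,d\mu(h)\lesssim_m1\quad\text{for all }m.
\]
The measure may change from line to line. Examples are the Dirac mass and $2^{dk}|K(2^kh)|\,dh$, where $K$ is a fixed Schwartz function and $k\ge j-5$. The class is closed under sums, convolutions and multiplication of $\mu$ by a fixed power of $\langle 2^jh\rangle$.

A positive function $\omega$ is \emph{$j$-moderate} if
\[
\omega(x+h)\le(1+2^{j/2}|h|)^N\omega(x)\qquad\text{for all }x,h .
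\]
In this case $1/\omega$ is $j$-moderate too.

\begin{lem}\label{lem.w}
Let $\omega$ be $j$-moderate.
\begin{enumerate}
\item[(i)] If $j\ge j_0$, then every average at scale $2^{-j}$ satisfies
\[
\int(1+2^{j/2}|h|)^{2N}d\mu(h)\lesssim1,\qquad \|\Av g\|_{L^2(\omega)}\lesssim\|g\|_{L^2(\omega)}.
\]
For all $j\ge0$ these bounds hold with $\lesssim_N$.
\item[(ii)] If $k\ge j\ge0$ and $g$ has spectrum in $\{|\xi|\le2^{k+1}\}$, then $\omega(x)|g(x)|^2\lesssim_N2^{dk}\|g\|^2_{L^2(\omega)}$.
\item[(iii)] Let $j\ge j_0$, let $\omega\in L^1$, and let $g\in H^1_{\rm loc}$ be periodic with spectrum in $\{|\xi|\ge2^{j-1}\}$. Then $\int\na(\omega g)\cdot\na g\ge0$.
\item[(iv)] Let $j\ge j_0$, let $\omega\in L^1$, and let $g$ be bounded and periodic. Then
$\|\pa_a\pa_b\Delta^{-1}g_{\ge j}\|_{L^2(\omega)}\lesssim\|g\|_{L^2(\omega)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) With $y=2^j|h|$ we have $(1+2^{-j/2}y)^{2N}\le1+2N2^{-j/2}(1+y)^{2N}$, which gives the first bound. The second follows from Minkowski's inequality and
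\[
\|g(\cdot-h)\|_{L^2(\omega)}\le(1+2^{j/2}|h|)^{N/2}\|g\|_{L^2(\omega)}.
\]

(ii) Write $g$ as its own convolution with $2^{dk}K(2^k\cdot)$ for a fixed Schwartz function $K$, and use the Cauchy--Schwarz inequality.

(iii) We have $g=\sum_{k\ge j-1}P_k^2\Delta^{-1}\div\na g$, so that $|g|\lesssim2^{-j}\Av\na g$. Moreover $|\na\omega|\le N2^{j/2}\omega$. By (i),
\[
\Big|\int g\na\omega\cdot\na g\Big|\lesssim N2^{-j/2}\int\omega|\na g|^2,
\]
and the claim follows for large $j_0$.

(iv) The operator $Z:g\mapsto\pa_a\pa_b\Delta^{-1}g_{\ge j}$ is bounded on $L^2(\R^d)$. Away from the origin, its kernel is bounded by $C_m|h|^{-d}\langle2^jh\rangle^{-m}$ for every $m$. Hence
\[
|\omega^{1/2}Zg-Z(\omega^{1/2}g)|(x)\lesssim_m\int\frac{(1+2^{j/2}|h|)^{N/2}-1}{|h|^d\langle2^jh\rangle^m}\,|\omega^{1/2}g|(x-h)\,dh .
\]
For $m=N$, the kernel on the right has $L^1$ norm $\lesssim_N2^{-j/2}$.
\end{proof}

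\section{The main inductive proposition}\label{sec.ind}

We treat both equations together. For SQG we set $f=\theta$, $d=2$ and $\beta=1/2$. For Euler we set $f=u$ and $\beta=0$. Replacing $f$ by $f(x_0+rx,rt)$ changes only the period and the viscosity, so we may assume that $x_0=0$ and $r=1$. Put $M=\sup_t[f(t)]_\alpha\le A$. We assume $M>0$, as otherwise $f$ is constant. Then
\begin{equation}\label{basic}
\|P_kf\|_{L^\infty}+\|u_k\|_{L^\infty}\lesssim2^{-\alpha k}M\quad(k\in\Z),\qquad \|f_{\ge j}\|_{L^\infty}\lesssim M\quad(j\ge0).
\end{equation}
Since $\alpha<1$, it follows that $\|\na u_{<0}\|_{L^\infty}\lesssim M$. Let $Y$ solve $Y'=u_{<0}(Y,t)$ with $Y(0)=0$.

Given $R\in[2,5/2]$ and $V>0$, we define, for $j\ge0$ and $0\le Vt\le1/4$,
\[
R_j(t)=R+2^{-j/4}-Vt,\qquad D_j(t)=B_{R_j(t)}(Y(t)).
\]
For $j\ge1$, let $D_j'(t)$ be the concentric ball of radius $\frac12(R_j+R_{j-1})$. Thus $D_j\subset D_j'\subset D_{j-1}$, and the gaps between these balls are comparable to $2^{-j/4}$.

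Let $F(y)=\int_{-\infty}^y\langle y'\rangle^{-N}dy'$. Fix a Schwartz function $\zeta\ge0$ with integral one and spectrum in $\{|\xi|\le1/8\}$, and put $\zeta_j=2^{dj}\zeta(2^j\cdot)$. Our weights are
\[
\chi_j=\zeta_j*F(y_j),\qquad \rho_j=2^{j/2}\zeta_j*F'(y_j),\qquad y_j(x,t)=2^{j/2}\big(R_j(t)-|x-Y(t)|\big),
\]
where the convolutions are in $x$.

\begin{lem}\label{lem.chi}
The weights $\chi_j$ and $\rho_j$ are $j$-moderate, and $\chi_j$ has spectrum in $\{|\xi|\le2^{j-3}\}$. Moreover,
\begin{gather}
|\na\chi_j|\le\rho_j\le N2^{j/2}\chi_j,\qquad(\pa_t+Y'\cdot\na)\chi_j=-V\rho_j,\label{chi1}\\
\chi_j\gtrsim_N1\ \text{ on }D_j,\qquad \|\chi_j\|_{L^1}+\|\chi_j\|_{L^\infty}\lesssim_N1,\qquad \chi_j\lesssim_N\chi_{j-3}\quad(j\ge3),\label{chi2}\\
\int_{\R^d\setminus D_j'}(\chi_j+\rho_j)\langle x-Y\rangle\,dx\lesssim_N2^{-j}2^{-Nj/8}\quad(j\ge1).\label{chi3}
\end{gather}
\end{lem}

\begin{proof}
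We have $F'(y+h)\le(1+|h|)^NF'(y)$. By integration, $F$ satisfies the same inequality, and so $F'\le NF$. This gives moderateness and \eqref{chi1}, both of which are preserved by convolution with $\zeta_j$.

By moderateness, $\chi_j$ is comparable to $F(y_j)$, with constants depending on $N$. The first two bounds in \eqref{chi2} follow. For the third, note that $\chi_{j-3}\gtrsim_N1$ on $D_{j-3}$, while $y_j\le y_{j-3}$ outside $D_{j-3}$.

Outside $D_j'$ we have $-y_j\gtrsim2^{j/4}$ and $F(y_j)\lesssim_N|y_j|^{1-N}$. The integral in \eqref{chi3} is therefore $\lesssim_N2^{j/2}2^{-j(N-1)/4}$, which suffices because $N\ge14$.
\end{proof}

The localized energy above frequency $2^j$ is
\begin{equation}\label{def.E}
E_j(t)=\sum_{k\ge j}\int\chi_j|\La^{-1/2}P_k\theta|^2\quad\text{for SQG},\qquad
E_j(t)=\int\chi_j|u_{\ge j}|^2\quad\text{for Euler}.
\end{equation}
By \eqref{basic} and \eqref{chi2}, $E_j\lesssim_NM^2$. We measure the Lipschitz size of the low frequencies by
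\[
\Ga_j=\sum_{k\le j+3}\big(|\na f_k|+2^k|f_k|+|\na u_k|+2^k|u_k|\big).
\]

\begin{prop}[Main inductive proposition]\label{prop.main}
There is $C_*=C_*(d,\alpha)$, independent of $N$, such that the following holds. Let $L\ge M$, $V=C_*L$, $T\le\min\{T_0,1/(4V)\}$ and $j\ge j_0(N)$. Suppose that
\begin{equation}\label{hyp}
\Ga_j(\cdot,t)\le L\quad\text{on }D_{j-1}(t),\qquad 0\le t\le T.
\end{equation}
Then, for $0\le t\le T$,
\begin{equation}\label{concl}
E_j(t)\le E_j(0)+C_NL\int_0^t\big(E_{j-3}(\tau)+2^{-Nj/8}M^2\big)\,d\tau .
\end{equation}
\end{prop}

\subsection{Proof of the main theorems}
Fix $N\ge 14+d$ with $N/8>2(s+\beta)$, and take $R=5/2$. In this subsection constants may depend on $s$, and hence on $N$. They do not depend on $V$, as long as $Vt\le1/4$. Put
\[
\cE_J(t)=\sum_{j=0}^J2^{2(s+\beta)j}E_j(t).
\]

\emph{Step 1: the energies control the Lipschitz norm.} Let $k\ge i+1\ge1$. For SQG, $\theta_k$ and $u_k$ are obtained from $\La^{-1/2}P_k\theta$ by multipliers of order $1/2$ localized at frequency $2^k$. For Euler, $u_k=P_k^2u_{\ge i}$. In both cases, lemma \ref{lem.w}(i) gives
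\begin{equation}\label{shell}
\|\na^mf_k\|_{L^2(\chi_i)}+\|\na^mu_k\|_{L^2(\chi_i)}\lesssim_m2^{(m+\beta)k}E_i^{1/2}.
\end{equation}
For $j\ge1$ and $1\le k\le j+3$, we use this with $i=\min\{k,j\}-1$. Then $k\le i+4$ and $D_{j-1}\subset D_i$. By lemma \ref{lem.w}(ii) and \eqref{chi2}, the $k$-th term of $\Ga_j$ is at most $C2^{(1+d/2-s)k}\cE_{j-1}^{1/2}$ on $D_{j-1}$. The terms with $k\le0$ add up to at most $CM$. Since $s>1+d/2$, there is $C_1\ge1$ such that
\begin{equation}\label{lip}
\Ga_j\le C_1\big(M+\cE_{j-1}^{1/2}\big)\quad\text{on }D_{j-1}.
\end{equation}

\emph{Step 2: the initial energy.} Choose a constant $a$ with $\|f(0)-a\|_{H^s(B_3)}\lesssim A$, and a cut-off $\phi\in C_c^\infty(B_3)$ which equals $1$ on $B_{2.8}$. Write $f(0)-a=f'+f''$, where $f'=\phi(f(0)-a)$. Then $\|f'\|_{H^s(\R^d)}\lesssim A$. The function $f''$ vanishes on $B_{2.8}$ and satisfies $|f''|\lesssim A\langle x\rangle$.

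For $j\ge j_0$ we have $D_j'(0)\subset B_{2.6}$. On this ball, $\La^{-1/2}P_kf''$ and $f''_{\ge k}$ are $O(2^{-Nk}A)$ for $k\ge0$, by the rapid decay of the kernels. Outside $D_j'(0)$ we use \eqref{basic} and \eqref{chi3}. This gives
\[
E_j(0)\lesssim\int_{|\xi|\ge2^{j-1}}|\xi|^{-2\beta}|\widehat{f'}(\xi)|^2\,d\xi+2^{-Nj/8}A^2 .
\]
We sum in $j$, and use $E_j\lesssim M^2$ for $j<j_0$. We obtain $C_2\ge1$ such that
\begin{equation}\label{init}
\sum_{j<j_0}2^{2(s+\beta)j}\sup_tE_j(t)+\sum_{j\ge j_0}2^{2(s+\beta)j}E_j(0)\le C_2A^2 .
\end{equation}

\emph{Step 3: the induction.} Put $L=C_1(1+\sqrt{2C_2})A$, $V=C_*L$ and $T=\min\{T_0,c/A\}$, with $c$ so small that $VT\le1/4$. We claim that, after decreasing $c$,
\begin{equation}\label{claim}
\cE_J(t)\le2C_2A^2\qquad\text{for all }J\ge0,\quad 0\le t\le T.
\end{equation}
For $J<j_0$ this is contained in \eqref{init}. Let $J\ge j_0$, and assume \eqref{claim} for $J-1$. By \eqref{lip}, hypothesis \eqref{hyp} holds for all $j_0\le j\le J$. Summing \eqref{concl} over these $j$, we find
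\[
\cE_J(t)\le C_2A^2+CLT\Big(\sup_{\tau\le T}\cE_{J-1}(\tau)+A^2\Big),
\]
with $C$ independent of $J$. This proves \eqref{claim} if $c$ is small. In particular,
\begin{equation}\label{lip2}
\Ga_j\le L\quad\text{on }B_{5/2-Vt}(Y(t)),\qquad j\ge1,\quad 0\le t\le T.
\end{equation}

\emph{Step 4: the $H^s$ bound.} Every $D_i(t)$ contains $B_{7/4}(Y(t))$. By \eqref{shell} with $i=k-1$, and by \eqref{claim}, we have for $k\ge1$
\[
\|f_k\|_{H^m(B_{7/4}(Y))}+\|u_k\|_{H^m(B_{7/4}(Y))}\lesssim_m2^{(m-s)k}c_k,\qquad \sum_kc_k^2\lesssim A^2 .
\]
Recall that if $\|h_k\|_{H^m}\le2^{(m-s)k}c_k$ for $m=0$ and for one integer $m>s$, then $\|\sum_{k\ge1}h_k\|_{H^s}\lesssim\|c\|_{\ell^2}$. Applying this after multiplication by a cut-off, we bound $f_{\ge1}$ and $u_{\ge1}$ in $H^s(B_{3/2}(Y))$ by $CA$. By \eqref{basic}, each derivative of positive order of $f_{<1}$ and $u_{<1}$ is bounded by a constant times $M$. Hence
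\[
\|f(t)\|_{s,Y(t),3/2}+\|u(t)\|_{s,Y(t),3/2}+\|u(t)-Y'(t)\|_{L^\infty(B_{3/2}(Y(t)))}\lesssim A .
\]
On these balls, $u$ is Lipschitz in $x$. It is also continuous in $t$, by weak continuity and the $H^s$ bound. After decreasing $c$ once more, the trajectory $X$ of $u$ issued from $0$ exists on $[0,T]$ and stays within distance $1/2$ of $Y$. This proves the first assertion.

\emph{Step 5: higher regularity.} Let $f(0)\in H^\sigma(B_3)$. We keep $L$, $V$ and $T$, but now take $R=2$ and $N\ge14+d$ with $N/8>2(\sigma+\beta)$. Because $C_*$ does not depend on $N$, proposition \ref{prop.main} applies with the same $V$. Its hypothesis holds for every $j\ge j_0(N)$, by \eqref{lip2}. Define $\cE_J$ with $\sigma$ in place of $s$. Step 2 and \eqref{concl} give
\[
\cE_J(t)\le C'+C'\int_0^t\cE_J(\tau)\,d\tau ,
\]
where $C'$ depends on the solution and on $\sigma$, but not on $J$. Gr\"onwall's inequality and step 4 complete the proof of theorems \ref{thm.sqg} and \ref{thm.euler}. \qed

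\subsection{Proof of corollary \ref{cor.zone}}
Let $x\notin\Sigma$ and $r=\operatorname{dist}(x,\Sigma)/4$. The assumptions give $A\lesssim Br^\alpha$. The theorems therefore apply up to time $t$ whenever $x$ belongs to
\[
U=\{x:\operatorname{dist}(x,\Sigma)>C(Bt)^{1/(1-\alpha)}\},
\]
with $C$ large. Near the trajectory of each $x\in U$, the velocity is divergence-free, continuous in time and smooth in space. The time-$t$ flow map $X_t$ is thus injective, open and measure preserving on $U$. The function $f(t)$ is smooth on $X_t(U)$, whose complement has measure $m(t)$.

For SQG, the equation holds classically near these trajectories, so $\theta(X_t(x),t)=\theta(x,0)$ on $U$. The integrals of $G(\theta(t))$ over $X_t(U)$ and of $G(\theta(0))$ over $U$ are equal, and the last estimate follows. \qed

\subsection{Heuristic outline of the inductive step}
The energy $E_j$ can increase in two ways. First, it can be fed by the strain of the frequencies below $2^j$. This happens at a rate bounded by $L$, and involves only frequencies above $2^{j-3}$. Second, energy which is already at high frequency can enter the ball from outside. Interactions among high frequencies may be arbitrarily fast, but they conserve the energy, so they appear only through a flux across the edge of the ball. This flux is at most $CM$ times the energy density there, and a boundary which retreats with speed $V\gg M$ outruns it. Near the edge of $D_j$ the energy $E_j$ gives no pointwise information. This is why $D_j$ is placed strictly inside $D_{j-1}$.

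In the next two sections we fix $j\ge j_0$, assume \eqref{hyp}, and write $\chi=\chi_j$, $\rho=\rho_j$ and $v=u_{<j}$. All averages are at scale $2^{-j}$. Put
\[
\Ga^*(x)=\sup_h\langle2^jh\rangle^{-2}\Ga_j(x-h).
\]
By \eqref{basic}, $\Ga_j\lesssim2^jM$ everywhere. Since $D_j'$ lies at distance $\gtrsim2^{-j/4}$ from the complement of $D_{j-1}$, hypothesis \eqref{hyp} gives
\begin{equation}\label{gstar}
\Ga^*\lesssim L\quad\text{on }D_j',\qquad \Ga^*\lesssim2^jM\quad\text{on }\R^d .
\end{equation}
Next, $|v-Y'|\le|u_{<0}-u_{<0}(Y)|+\sum_{0\le k<j}|u_k|$. This is $\lesssim L$ on $D_j'$, and $\lesssim 2^jM\langle x-Y\rangle$ everywhere. By \eqref{chi1} and \eqref{chi3}, there is $C_0=C_0(d,\alpha)$ such that every function $e$ with $0\le e\lesssim M^2$ satisfies
\begin{equation}\label{sweep}
\int(\pa_t\chi+v\cdot\na\chi)\,e\le(C_0L-V)\int\rho\,e+C_N2^{-Nj/8}M^3 .
\end{equation}

\section{The inductive step for SQG}\label{sec.sqg}

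Put
\[
A_k=\La^{-1/2}P_k,\qquad g_k=A_k\theta,\qquad \eta=\theta_{<j},\qquad w=\theta_{\ge j},\qquad z=u_{\ge j}.
\]
The kernel $\kappa_k$ of $A_k$ is real and even. For $l\ge j-3$ we have
\begin{equation}\label{gl}
|g_l|\lesssim2^{-l/2}M,\qquad|\theta_l|+|u_l|+2^{-l}|\na\theta_l|\lesssim2^{l/2}\Av g_l .
\end{equation}

\subsection{Interactions with the low frequencies}
Let $n=j-3$ and $k\ge j$. The product $u_{<n}\cdot\na\theta_{<n}$ has spectrum in $\{|\xi|\le2^{j-2}\}$, so $A_k$ annihilates it. Also $A_k\theta_{\ge n}=g_k$. Consequently,
\begin{equation}\label{geq}
\pa_tg_k+v\cdot\na g_k+Q_k+A_k\div(zw)=\nu\Delta g_k,
\end{equation}
where
\[
Q_k=[A_k,v\cdot\na]\theta_{\ge n}+A_k\big((v-u_{<n})\cdot\na\theta_{<n}\big)+A_k(z\cdot\na\eta).
\]
Expand $\theta_{\ge n}$, $v-u_{<n}$ and $z$ into shells $l\ge n$. The other factor in each product has spectrum in $\{|\xi|\le2^j\}$, so only the shells with $|l-k|\le5$ contribute. For the commutator we write
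\[
[A_k,v\cdot\na]\theta_l(x)=\int\kappa_k(h)\big(v(x-h)-v(x)\big)\cdot\na\theta_l(x-h)\,dh,
\]
and use $|v(x-h)-v(x)|\le|h|\langle2^jh\rangle^2\Ga^*(x)$. For the other two terms we use
\[
|\na\theta_{<n}(x-h)|+|\na\eta(x-h)|\le2\langle2^jh\rangle^2\Ga^*(x).
\]
Together with \eqref{gl}, this gives
\[
|Q_k|\lesssim\Ga^*\sum_{l\ge n,\ |l-k|\le5}\Av g_l .
\]
On $D_j'$ we now apply \eqref{gstar}, lemma \ref{lem.w}(i) and $\chi_j\lesssim_N\chi_{j-3}$. Outside $D_j'$ we apply \eqref{gstar}, \eqref{gl} and \eqref{chi3}. We obtain
\begin{equation}\label{Qest}
\sum_{k\ge j}\int\chi|g_k||Q_k|\lesssim_NLE_{j-3}+2^{-Nj/8}M^3 .
\end{equation}

\subsection{Interactions among the high frequencies}
When \eqref{geq} is multiplied by $\chi g_k$ and integrated, the last term on the left gives $-\int wz\cdot\na A_k(\chi g_k)$. Write
\[
\na A_k(\chi g_k)=\chi\na\La^{-1}\theta_k+G_k,\qquad G_k=[\na A_k,\chi]g_k .
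\]
As $J\to\infty$, the sums $\sum_{k=j}^J\na\La^{-1}\theta_k$ converge to $\na\La^{-1}w$ in $L^2$ of the torus, and they are bounded there uniformly in time. The product $wz$ is bounded in the same space. Since $z=\na^\perp\La^{-1}w$ is pointwise orthogonal to $\na\La^{-1}w$, we get
\begin{equation}\label{cancel}
\lim_{J\to\infty}\sum_{k=j}^J\int\chi\,wz\cdot\na\La^{-1}\theta_k=0,
\end{equation}
boundedly in time. This is the local form of the conservation of the Hamiltonian.

What remains is a flux. The velocity $z$ need not be bounded, but the next lemma shows that this causes no logarithmic loss.

\begin{lem}\label{lem.flux}
Let $a_k=\|g_k\|_{L^2(\rho)}$. Then, with a constant independent of $N$,
\[
\sum_{k\ge j}\Big|\int wz\cdot G_k\Big|\lesssim M\sum_{k\ge j}a_k^2 .
\]
\end{lem}

\begin{proof}
By \eqref{chi1} and moderateness, $|\chi(x-h)-\chi(x)|\le|h|(1+2^{j/2}|h|)^N\rho(x)$. Hence
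\[
|G_k(x)|\le\rho(x)\int|h||\na\kappa_k(h)|(1+2^{j/2}|h|)^N|g_k(x-h)|\,dh .
\]
The function $G_k$ has spectrum in $\{|\xi|\le2^{k+2}\}$. Applying lemma \ref{lem.w}(i) with the weights $\rho$ and $1/\rho$, we obtain
\begin{equation}\label{Gk}
\|G_k\|_{L^2(1/\rho)}+2^{-k}\|\na G_k\|_{L^2(1/\rho)}\lesssim2^{-k/2}a_k .
\end{equation}
Expand $z=\sum_{l\ge j}u_l$, and put $I_{k,l}=\int wu_l\cdot G_k$.

If $l\le k+5$, then \eqref{basic}, \eqref{gl} and \eqref{Gk} give
\[
|I_{k,l}|\le\|w\|_{L^\infty}\|u_l\|_{L^2(\rho)}\|G_k\|_{L^2(1/\rho)}\lesssim M2^{(l-k)/2}a_la_k .
\]

Now let $l>k+5$, and put $\Theta=\sum_{|m-l|\le3}\theta_m$. The spectrum of $u_l\cdot G_k$ lies in $\{2^{l-2}\le|\xi|\le2^{l+2}\}$, and that of $w-\Theta$ avoids $\{2^{l-3}<|\xi|<2^{l+3}\}$. We may therefore replace $w$ by $\Theta$ in $I_{k,l}$. Moreover $u_l=K_l*\Theta$, where $K_l$ is the kernel of $\na^\perp\La^{-1}P_l^2$. As $K_l$ is odd, symmetrization gives
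\[
I_{k,l}=\frac12\iint K_l(h)\cdot\big(G_k(x)-G_k(x-h)\big)\,\Theta(x)\,\Theta(x-h)\,dx\,dh .
\]
We bound $\Theta(x-h)$ by $CM$ and use
\[
\|G_k-G_k(\cdot-h)\|_{L^2(1/\rho)}\le|h|(1+2^{j/2}|h|)^{N/2}\|\na G_k\|_{L^2(1/\rho)} .
\]
By lemma \ref{lem.w}(i), \eqref{gl} and \eqref{Gk},
\[
|I_{k,l}|\lesssim M2^{-l}\|\na G_k\|_{L^2(1/\rho)}\|\Theta\|_{L^2(\rho)}\lesssim M2^{(k-l)/2}a_k\sum_{|m-l|\le3}a_m .
\]
All the indices $m$ here are at least $j$. The lemma follows from Young's inequality for convolutions on $\ell^2$.
\end{proof}

\subsection{Conclusion}
Each $g_k$ is smooth in space and Lipschitz in time. Multiply \eqref{geq} by $2\chi g_k$, integrate in space and time, and sum over $j\le k\le J$. The viscous terms are non-positive by lemma \ref{lem.w}(iii). Let $J\to\infty$ using \eqref{cancel}. Then apply \eqref{sweep} with $e=\sum_{k\ge j}g_k^2$, together with \eqref{Qest} and lemma \ref{lem.flux}. The result is
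\[
E_j(t)-E_j(0)\le\int_0^t\Big[(C_0L+CM-V)\sum_{k\ge j}a_k^2+C_NLE_{j-3}+C_N2^{-Nj/8}M^3\Big]d\tau ,
\]
where $C$ does not depend on $N$. Since $M\le L$, the choice $C_*\ge C_0+C$ proves proposition \ref{prop.main} for SQG. \qed

\section{The inductive step for Euler}\label{sec.euler}

Let $S$ be the multiplier $g\mapsto g_{<j}$, so that $v=Su$. Put
\[
w=u_{\ge j},\qquad v'=u_{<j-3},\qquad w'=u_{\ge j-3},\qquad v''=v-v'=Sw' .
\]
Since $w=w'-Sw'$, we have $|w|+|v''|\lesssim\Av w'$. Moreover $|w'|\lesssim M$, and $\|w'\|^2_{L^2(\chi)}\lesssim_NE_{j-3}$ by \eqref{chi2}.

We call a quantity \emph{harmless} if its absolute value is at most $C_N\int\chi\,\Ga^*(\Av w')^2$ for some average $\Av$. By \eqref{gstar}, \eqref{chi3} and lemma \ref{lem.w}(i), a harmless quantity is
\begin{equation}\label{harmless}
\lesssim_NLE_{j-3}+2^{-Nj/8}M^3 .
\end{equation}

\subsection{The relative energy}
The field $v$ is smooth in space and Lipschitz in time. It solves
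\[
\pa_tv+v\cdot\na v+\na Sp-\nu\Delta v=b,\qquad b:=v\cdot\na v-S\div(u\otimes u).
\]
Suppose first that $\nu=0$. Apply \eqref{lei} to the periodization of $\chi$, subtract the weak formulation tested with $\chi v$, and add the evolution of $\frac12\int\chi|v|^2$. With $q=p-Sp$, this gives
\begin{equation}\label{rel}
\frac12E_j\Big|_0^t\le\int_0^t\!\!\int\frac12(\pa_t\chi+u\cdot\na\chi)|w|^2+q\,w\cdot\na\chi-\chi\,w\cdot(w\cdot\na v)-\chi\,w\cdot b\,dx\,d\tau .
\end{equation}
If $\nu>0$, the same calculation is classical and produces the additional term $-\nu\int_0^t\int\na(\chi w):\na w$. This is non-positive by lemma \ref{lem.w}(iii), so \eqref{rel} holds in all cases.

We estimate the four terms in turn. In the first, we write $u=v+w$ and use \eqref{sweep} and $|w|\lesssim M$. Its spatial integral is at most
\[
\frac12(C_0L+CM-V)\int\rho|w|^2+C_N2^{-Nj/8}M^3 .
\]
The third term is harmless, because $|\na v|\le\Ga^*$.

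\subsection{The pressure}
The operator $1-S$ annihilates $v'\otimes v'$. All the fields involved are divergence-free, so $q=q_1+q_2$, with
\begin{align*}
q_1&=(1-S)(-\Delta)^{-1}\div\div(w\otimes w),\\
q_2&=(1-S)(-\Delta)^{-1}\div\big(2w\cdot\na v+v''\cdot\na v''+2v''\cdot\na v'\big).
\end{align*}
By lemma \ref{lem.w}(iv), $\|q_1\|_{L^2(\rho)}\lesssim M\|w\|_{L^2(\rho)}$. Therefore
\[
\int|q_1\,w\cdot\na\chi|\le CM\int\rho|w|^2,
\]
with $C$ independent of $N$. The kernel of $(1-S)(-\Delta)^{-1}\div$ is dominated by $2^{-j}$ times an average, so $|q_2|\lesssim2^{-j}\Ga^*\Av w'$. Since $2^{-j}|\na\chi|\le N\chi$, the term $\int q_2\,w\cdot\na\chi$ is harmless.

\subsection{The subgrid stress}
As $S(v'\cdot\na v')=v'\cdot\na v'$, we have
\[
b=[v'\cdot\na,S]w'+v''\cdot\na v-S(w'\cdot\na v')-S\div(w'\otimes w').
\]
If $K$ is the kernel of $S$, then
\[
[v'\cdot\na,S]w'(x)=\int\na K(h)\cdot\big(v'(x)-v'(x-h)\big)\,w'(x-h)\,dh .
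\]
Each of the first three terms of $b$ is thus $\lesssim\Ga^*\Av w'$, and their contribution to \eqref{rel} is harmless.

For the last term we integrate by parts:
\[
\int\chi w\cdot S\div(w'\otimes w')=-\int\na S(\chi w):w'\otimes w' .
\]
The spectrum of $\chi u_{\ge j+2}$ lies outside $\{|\xi|\le2^j\}$, so $S(\chi w)=S(\chi(u_j+u_{j+1}))$. Since $2^j|u_j+u_{j+1}|\le\Ga_j$ and $\chi$ is moderate, it follows that $|\na S(\chi w)|\lesssim_N\chi\,\Ga^*$. This term is harmless as well.

\subsection{Conclusion}
Inserting these estimates and \eqref{harmless} into \eqref{rel}, we find
\[
E_j(t)-E_j(0)\le\int_0^t\Big[(C_0L+CM-V)\int\rho|w|^2+C_NLE_{j-3}+C_N2^{-Nj/8}M^3\Big]d\tau ,
\]
where $C$ does not depend on $N$. As before, $C_*\ge C_0+C$ gives \eqref{concl}. This completes the proof of proposition \ref{prop.main}. \qed

\begin{thebibliography}{99}

\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).

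\bibitem{BJN} E. Bru\`e, R. Jin, Q.-H. Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, arXiv:2608.16641.

\bibitem{BSV} T. Buckmaster, S. Shkoller, V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{CW} D. Chae, J. Wolf, \emph{On the local Type I conditions for the 3D Euler equations}, Arch. Ration. Mech. Anal. 230 (2018).

\bibitem{CMX} Q. Chen, C. Miao, Y. Xie, \emph{Instantaneous gap loss of Sobolev regularity for the surface quasi-geostrophic equation}, arXiv:2610.12011.

\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity 21 (2008).

\bibitem{CET} P. Constantin, W. E, E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

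\bibitem{Daf} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. 70 (1979).

\bibitem{DGR} M. Dai, V. Giri, R.-O. Radu, \emph{An Onsager-type theorem for SQG}, arXiv:2407.02582.

\bibitem{DR} J. Duchon, R. Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity 13 (2000).

\bibitem{GK} B. Gebhard, J. J. Kolumb\'an, \emph{On bounded two-dimensional globally dissipative Euler flows}, SIAM J. Math. Anal. 54 (2022).

\bibitem{GR} V. Giri, R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).

\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).

\bibitem{IL} P. Isett, S. Looi, \emph{A proof of Onsager's conjecture for the SQG equation}, arXiv:2407.02578.

\bibitem{IM} P. Isett, A. Ma, \emph{On the conservation laws and the structure of the nonlinearity for SQG and its generalizations}, arXiv:2403.08279.

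\bibitem{IV} P. Isett, V. Vicol, \emph{H\"older continuous solutions of active scalar equations}, Ann. PDE 1 (2015).

\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions}, Invent. Math. 196 (2014).

\bibitem{Mar} F. Marchand, \emph{Weak-strong uniqueness criteria for the critical quasi-geostrophic equation}, Phys. D 237 (2008).

\bibitem{Res} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011).

\bibitem{Wie} E. Wiedemann, \emph{Localised relative energy and finite speed of propagation for compressible flows}, J. Differential Equations 265 (2018).

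\bibitem{Yuz} U. K. Yuzbasioglu, \emph{Uniqueness of Leray solutions to critical dissipative SQG for generic supercritical initial data}, arXiv:2612.15191.

\end{thebibliography}

\end{document}
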